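# Spatially quasiperiodic traveling water waves with incommensurate wavenumbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-dimensional gravity–capillary waves that travel without change of shape and are not periodic in space. At a suitable speed, the linearized problem has two wavenumbers $k_1<k_2$. When their ratio is irrational, the Stokes expansion contains small divisors. The corresponding waves have been computed by Wilkening and Zhao, who left their existence open. We prove that the expansion converges whenever $k_1/k_2$ satisfies the Bruno condition, and hence for almost every ratio. This gives an analytic two-parameter family of spatially quasiperiodic traveling waves, in infinite as well as finite depth, with no small amplitudes excluded. The proof lifts the problem to a two-dimensional torus and compares the linearized equation with an effective operator made of infinitely many $2\times2$ blocks. Translation invariance and the variational structure allow the small divisors to be factored out of all the blocks at once.

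## 1. Introduction

Consider an infinitely deep ideal fluid in the plane, with gravity $g>0$ and surface tension $\tau>0$. For every speed $c>(4g\tau)^{1/4}$, the dispersion relation $c^2k=g+\tau k^2$ has two roots $0<k_1<k_2$. In a frame moving with speed $c$, the linearized equations therefore have the steady surface
$$2\varepsilon_1\cos k_1x+2\varepsilon_2\cos k_2x. \tag{1.1}$$

If $k_1/k_2$ is rational, this surface is periodic. The nonlinear problem can then be reduced to finitely many equations, and its solutions include the Wilton ripples [Wi, RS, TJ].

This article concerns irrational ratios. The nonlinearity now generates all the wavenumbers $j_1k_1+j_2k_2$, $j\in\mathbb Z^2$. Infinitely many of them lie in any neighborhood of $\pm k_1$ or $\pm k_2$, so the linearized operator has no bounded inverse, even after its kernel is removed.

Our main result, Theorem 4.1, states that the expansion beginning with (1.1) nevertheless converges, under a mild arithmetic condition on $k_1/k_2$.

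### 1.1. Mathematical framework

Let $h\in(0,\infty]$. A *steady wave* consists of a surface $y=\Xi(x)$ and a stream function $\psi$ such that
$$
\begin{cases}
\Delta\psi=0 &\text{for } -h<y<\Xi(x),\\
\psi=\text{const},\quad \tfrac12|\nabla\psi|^2+gy-\tau\kappa=\text{const} &\text{for } y=\Xi(x),
\end{cases}\tag{1.2}
$$
where $\kappa=\Xi''/(1+\Xi'^2)^{3/2}$. If $h<\infty$, we require $\psi$ to be constant on $y=-h$. If $h=\infty$, we require $\nabla\psi\to(0,-c)$ as $y\to-\infty$.

A wave is *spatially quasiperiodic* if $\Xi$ is the restriction of a continuous function on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ to a line of irrational slope.

**Question.** For irrational $k_1/k_2$, is (1.1) the leading term of a spatially quasiperiodic solution of (1.2)? If so, for which amplitudes $(\varepsilon_1,\varepsilon_2)$?

### 1.2. Main contributions

**Existence and convergence.** If $k_1/k_2$ satisfies the Bruno condition (4.1), the answer is yes for *all* small amplitudes. The profile, the speed and the surface tension are analytic in $(\varepsilon_1,\varepsilon_2)$; see Theorems 4.1 and 4.2. In deep water, $g$ and $\tau$ can both be prescribed, and a family of such waves bifurcates at almost every speed above $(4g\tau)^{1/4}$; see Corollary 4.3.

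**A block-diagonal effective operator.** We adapt the approach of Amenoagbadji and Weinstein [AW] to Schrödinger operators with an irrational line defect. They lift the problem to a higher dimension, where it is periodic but degenerate elliptic. They label the infinitely many nearly resonant modes by a countable set $\mathbb L$, attach one block of an effective operator to each label, and bound the coupling uniformly over $\mathbb L$.

Their expansion is taken at a positive distance from the effective spectrum. Here we must invert at a point where that spectrum accumulates. To do so, we write a nearly resonant perturbation as a slow modulation of two phases and two amplitudes. We show that the phase unknowns and the phase equations each carry one factor of the small divisor. Once these factors are removed, the blocks are uniformly invertible and every coefficient of the coupling is a bounded operator (Propositions 5.3 and 5.4).

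### 1.3. Further discussion and future directions

We do not know whether the Bruno condition is necessary, and we do not study stability in time. Our waves are small and rely on surface tension. Computations in [WZ3] indicate that quasiperiodic pure gravity waves bifurcate from steep Stokes waves. A proof along the present lines would require information on the Bloch spectrum of those Stokes waves.

### 1.4. Motivation and previous work

Bridges and Dias [BD] studied spatially quasiperiodic gravity–capillary waves in a weakly nonlinear approximation. The closest work to ours is that of Wilkening and Zhao [WZ1, WZ2]. They formulated the full problem on a torus in conformal variables and computed two-parameter families of solutions. They also derived the formal expansion in deep water and identified its small divisors.

In finite depth, small steady waves lie on a finite-dimensional center manifold of finite smoothness, to which classical KAM theory can be applied. In infinite depth, essential spectrum through the origin prevents this reduction; see [DI]. To our knowledge, neither existence in infinite depth nor convergence of the expansion at any depth has been proved before.

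Small divisor theorems are available for standing waves [IPT], doubly periodic three-dimensional waves [IP], and waves quasiperiodic in time [BBHM, BFM, FG]. These waves are periodic in space, and they are constructed for Cantor sets of parameters.

Two classical ideas enter our proof. The first is to factor a linearized Euler–Lagrange equation using the derivatives of the solution, as in [SZ, LM], and in [dlL] for long-range lattice interactions with sufficient decay. In deep water the equation contains $|D|$, whose symbol has a corner, and Section 7 gives an argument that tolerates this corner. The second idea is Bruno's method of doubling the order of a formal solution [Br]. For ordinary differential equations, convergence of expansions with adjustable parameters goes back to Moser [Mo]. The nearest finite-dimensional analogue of Theorem 4.1 is in [CGP].

None of the results cited in this introduction is assumed in the proofs.

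### 1.5. Outline

Section 2 introduces the lifted equation, and Section 3 constructs its formal solution. The main results are stated in Section 4. Section 5 introduces the effective operator. Section 6 proves convergence using a bound established in Section 7. Appendix A recovers the fluid flow.

### Notation and conventions

- We set $\omega=(k_1,k_2)$, with $0<k_1<k_2$ and $k_1/k_2\notin\mathbb Q$. The indices $s,s'$ take the values $1,2$.
- The standard basis of $\mathbb Z^2$ is $e_1,e_2$, and $|j|=|j_1|+|j_2|$.
- On $\mathbb T^2$, we write $E_j=e^{ij\cdot\theta}$, $\chi_s=2\cos\theta_s$ and $\chi_s'=-2\sin\theta_s$. The mean of $f$ is $\langle f\rangle$. *Even* and *odd* refer to $\theta\mapsto-\theta$.
- We use the norm $\|f\|=\sum_j|\hat f(j)|$, which satisfies $\|f\tilde f\|\le\|f\|\|\tilde f\|$. For vectors and matrices we sum over the entries. The degree of a trigonometric polynomial is the largest $|j|$ in its spectrum.
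- We set $\partial=\omega\cdot\nabla_\theta$ and $D=-i\partial$. The operator $\partial^{-1}$ multiplies $E_j$ by $(i\omega\cdot j)^{-1}$ for $j\ne0$, and annihilates constants.
- The small divisors are measured by
$$\Psi(n)=\max\big(\{1\}\cup\{|\omega\cdot j|^{-1}:0<|j|\le n\}\big).$$
- Constants $C$ depend only on $g,h,k_1,k_2$, and are locally uniform in $(k_1,k_2)$.

## 2. The lifted equation and its dispersion relation

### 2.1. The equation on the torus

Define
$$\Lambda(\xi)=\xi\coth(h\xi)\quad(h<\infty),\qquad \Lambda(\xi)=|\xi|\quad(h=\infty),$$
and
$$m(\xi)=(1,\ i\xi,\ \Lambda(\xi))^\top,\qquad M=m(D),\qquad M^\top=m(-D)^\top.$$
The function $m$ is Lipschitz on $\mathbb R$, and $m''$ is bounded on $\mathbb R\setminus\{0\}$. We also write $\Lambda$ for $\Lambda(D)$.

For a parameter $\mu=(b,\tau)$, consider the Lagrangian density
$$
\mathcal L(y_0,y_1,y_2;\mu)=\frac b2y_0y_2-\frac g2y_0^2(1+y_2)-\tau\Big(\sqrt{(1+y_2)^2+y_1^2}-1-y_2\Big).
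$$
It is analytic near $y=0$, where it vanishes together with its gradient. It is even in $y_1$ and affine in $\mu$. Its Euler–Lagrange equation, for $\eta:\mathbb T^2\to\mathbb R$, is
$$F(\eta,\mu):=M^\top\nabla_y\mathcal L(M\eta;\mu)=0.\tag{2.1}$$

This is Babenko's equation with surface tension [Ba, BDT], lifted to $\mathbb T^2$. The function $\alpha\mapsto\eta(\omega\alpha)$ is the surface elevation in a conformal coordinate, and $b=c^2$ in deep water. Appendix A shows that the solutions we construct give solutions of (1.2).

The equation is degenerate, since it involves derivatives only in the direction $\omega$. The map $F(\cdot,\mu)$ commutes with all translations of $\mathbb T^2$ and with the reflection $\theta\mapsto-\theta$.

### 2.2. The resonant wavenumbers

The linear part of $F$ has symbol $b\Lambda(\xi)-g-\tau\xi^2$.

**Lemma 2.1.** *There is a unique $\mu_0=(b_0,\tau_0)$ such that*
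$$d(\xi):=b_0\Lambda(\xi)-g-\tau_0\xi^2$$
*vanishes at $k_1$ and $k_2$. Moreover:*

*(a) $b_0>0$ and $\tau_0>0$.*

*(b) The only real zeros of $d$ are $\pm k_1,\pm k_2$, and they are simple. Outside any neighborhood of them, $|d(\xi)|/(1+\xi^2)$ is bounded below by a positive constant.*

*(c) The vectors $\mathbf n_s=(\Lambda(k_s),-k_s^2)$, $s=1,2$, are linearly independent.*

*Proof.* Write $\Lambda(\xi)=P(\xi^2)$. The function $P$ is nonnegative, increasing and strictly concave on $[0,\infty)$. This is clear for $h=\infty$. For $h<\infty$ it follows from
$$\xi\coth(h\xi)=\frac1h+\frac2h\sum_{n\ge1}\frac{\xi^2}{\xi^2+n^2\pi^2/h^2}.$$
The line through the points of its graph above $k_1^2$ and $k_2^2$ has slope $\alpha_1>0$ and intercept $\alpha_0>P(0)\ge0$. It meets the graph only at these points, and does so transversally.

Take $b_0=g/\alpha_0$ and $\tau_0=b_0\alpha_1$. Since $d(\xi)\sim-\tau_0\xi^2$ at infinity, (a) and (b) follow. Finally, $\det(\mathbf n_1,\mathbf n_2)=\alpha_0(k_1^2-k_2^2)\ne0$, which gives (c) and uniqueness. ∎

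## 3. The formal expansion

We seek a solution of the form
$$\eta=\sum_{n\ge1}\eta_n(\theta;\varepsilon),\qquad \mu=\mu_0+\sum_{n\ge1}\mu_n(\varepsilon),\tag{3.1}$$
where $\eta_n$ and $\mu_n$ are homogeneous polynomials of degree $n$ in $\varepsilon=(\varepsilon_1,\varepsilon_2)$. The amplitudes are normalized by
$$\eta_1=\varepsilon_1\chi_1+\varepsilon_2\chi_2,\qquad \hat\eta_n(\pm e_s)=0\quad(n\ge2).\tag{3.2}$$
Call a monomial $\varepsilon_1^{a_1}\varepsilon_2^{a_2}E_j$ *admissible* if $|j_s|\le a_s$ and $j_s\equiv a_s \pmod 2$ for both $s$.

**Lemma 3.1.** *Equation (2.1) has a unique formal solution (3.1)–(3.2) whose terms are combinations of admissible monomials and are even in $\theta$. These terms are real for real $\varepsilon$. In particular, $\eta_n$ has degree at most $n$ in $\theta$, and $\mu_n$ is a polynomial in $\varepsilon_1^2,\varepsilon_2^2$.*

*Proof.* The terms of order one in (2.1) vanish by the choice of $\mu_0$. At order $n\ge2$, the equation reads
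$$d(D)\eta_n+\sum_s(\mathbf n_s\cdot\mu_{n-1})\,\varepsilon_s\chi_s=T_n,$$
where $T_n$ depends only on $\eta_1,\dots,\eta_{n-1}$ and $\mu_0,\dots,\mu_{n-2}$. Products and Fourier multipliers preserve the span of the admissible monomials. By induction, $T_n$ lies in this span and is real and even.

In particular, $\hat T_n(e_s)$ is $\varepsilon_s$ times a polynomial in $\varepsilon_1^2,\varepsilon_2^2$. By Lemma 2.1(c), the equations for the modes $\pm e_s$ determine $\mu_{n-1}$. For all other modes, irrationality gives $d(\omega\cdot j)\ne0$, and $\hat\eta_n(j)=\hat T_n(j)/d(\omega\cdot j)$. ∎

A direct estimate of this recursion loses a small divisor at every order. The proof below loses a fixed number of them each time the order is doubled.

## 4. Main theorem

### 4.1. Statement of the main results

The *Bruno condition* is
$$\mathfrak B:=\sum_{N\in\{1,2,4,8,\dots\}}\frac{\log\Psi(N)}{N}<\infty.\tag{4.1}$$
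Its validity depends only on $k_1/k_2$. It holds whenever $\Psi$ grows at most polynomially, and thus for almost every ratio. We write $|\varepsilon|=\max_s|\varepsilon_s|$.

**Theorem 4.1 (Convergence).** *Let $g>0$ and $h\in(0,\infty]$, and assume (4.1). There is a radius $r_*\ge C^{-1}e^{-64\mathfrak B}$ such that the series (3.1) converge absolutely and locally uniformly in the complex domain*
$$|\varepsilon|\,e^{\max_s|\operatorname{Im}\theta_s|}<r_*.$$
*For all sufficiently small real $\varepsilon$, their sums give a real analytic solution of (2.1).*

**Theorem 4.2 (Quasiperiodic waves).** *Under the same assumptions, let $\varepsilon\in\mathbb R^2$ be sufficiently small and write $\mu=(b(\varepsilon),\tau(\varepsilon))$. There are a real analytic function $Z$ on $\mathbb T^2$ and a number $\rho$, with*
$$Z=\varepsilon_1\chi_1+\varepsilon_2\chi_2+O(|\varepsilon|^2),\qquad \rho=1+O(|\varepsilon|^2),$$
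*such that the following hold for every $\theta^0\in\mathbb T^2$.*

*(a) The function $\Xi(x)=Z(\theta^0+\omega x/\rho)$ is the surface of a steady wave with gravity $g$ and surface tension $\tau(\varepsilon)$. If $h=\infty$, then $\rho=1$ and $c^2=b(\varepsilon)$.*

*(b) If $\varepsilon_1\varepsilon_2\ne0$, then $\Xi$ is not periodic. If in addition $\theta^0\notin\{0,\pi\}^2+\mathbb R\omega$, it has no vertical axis of symmetry.*

**Corollary 4.3 (A prescribed deep fluid).** *Let $h=\infty$ and fix $g,\tau>0$. For almost every $c_0>(4g\tau)^{1/4}$ and every sufficiently small $\varepsilon$ with $\varepsilon_1\varepsilon_2\ne0$, there is a nonperiodic, spatially quasiperiodic steady wave for these values of $g$ and $\tau$. Its speed is $c_0+O(|\varepsilon|^2)$. Its basic wavenumbers are a common multiple $1+O(|\varepsilon|^2)$ of the two roots of $c_0^2k=g+\tau k^2$.*

### 4.2. Strategy for the proof of Theorem 4.1

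1. We linearize (2.1) along the formal solution. Translation invariance gives two exact null vectors (Section 5.1).
2. We use these vectors to parametrize the nearly resonant modes. This turns the linearized equation into an operator series $\mathcal D=\sum t^n\mathcal D_n$, with $\mathcal D_0$ block diagonal and boundedly invertible (Sections 5.2 and 5.3).
3. We bound $\mathcal D_n$ using only the single factor $\Psi(n+2)$, although it acts on modes with arbitrarily small divisors (Section 7).
4. The coefficients of orders $N,\dots,2N-1$ solve a linear equation determined by the lower orders. Solving it reduces the radius by a controlled factor, and (4.1) keeps the product of these factors positive (Section 6).

## 5. Reduction to a block-diagonal effective operator

### 5.1. Linearization along the formal solution

Fix $\zeta\in\mathbb C^2$ with $|\zeta_1|=|\zeta_2|=1$. All bounds below are uniform in $\zeta$. Substitute $\varepsilon=t\zeta$ in (3.1), and write
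$$\eta=tv,\qquad v=\sum_{n\ge0}v_nt^n,\qquad v_n=\eta_{n+1}(\cdot\,;\zeta),\qquad \mu=\sum_{n\ge0}\mu_nt^n.$$
In Sections 5–7, series in $t$ are formal, and the subscript $n$ denotes the coefficient of $t^n$. Equation (2.1) becomes
$$\mathcal F(v,\mu):=M^\top W(v,\mu)=0,\qquad W(v,\mu)=t^{-1}\nabla_y\mathcal L(tMv;\mu).$$
The derivative of $\mathcal F$ at the formal solution is $(\dot v,\dot\mu)\mapsto L\dot v+G\dot\mu$, where
$$L=M^\top qM,\qquad q=\nabla_y^2\mathcal L(tMv;\mu),\qquad G=M^\top\partial_\mu W.$$
At order zero,
$$L_0=d(D),\qquad G_0\dot\mu=\sum_s\zeta_s(\mathbf n_s\cdot\dot\mu)\chi_s.\tag{5.1}$$

Since $q$ is a symmetric matrix,
$$\langle \tilde f\,Lf\rangle=\langle f\,L\tilde f\rangle.\tag{5.2}$$
No complex conjugation is involved here. Since $v$ is even, $G$ is even and $L$ commutes with reflection.

Set $u_s=\zeta_s^{-1}\partial_{\theta_s}v$. Differentiating $\mathcal F(v,\mu)=0$ in $\theta_s$ gives
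$$Lu_s=0.\tag{5.3}$$
The series $u_s$ is odd, and $u_{s,0}=\chi_s'$.

For a series $f$, put $[f]=\sum_n\|f_n\|t^n$, and let $\ll$ denote coefficientwise inequality. Our goal is to prove that
$$\nu(t)=t+\sum_{n\ge1}\nu_nt^n,\qquad \nu_n=(n+1)\|v_n\|+|\mu_n|,$$
has a positive radius of convergence. We also set $\nu^{(N)}(t)=t+\sum_{1\le n<N}\nu_nt^n$.

**Lemma 5.1.** *There is $C_0\ge1$ such that each of $[u_s]$, $[q]$, $[W]$, $[\partial_\mu W]$, and each product of at most three of them, is majorized by*
$$\sum_{n\ge0}A_nt^n:=\frac{C_0}{1-C_0\nu(t)}.$$
*The coefficient $q_n$ has degree at most $n$. The coefficients $u_{s,n}$, $W_n$ and $(\partial_\mu W)_n$ have degree at most $n+1$. If $v$ and $\mu$ are truncated to orders below $N$, the same statements hold with $\nu^{(N)}$ in place of $\nu$.*

*Proof.* Since $v_n$ has degree at most $n+1$, we have $[Mv]+[u_s]+[\mu]\ll C(1+\nu)$. Hence $[tMv]\ll C\nu(1-\nu)^{-1}$. By Cauchy's estimates, any function analytic near $0$, evaluated at $tMv$, has a majorant of the form $C(1-C\nu)^{-1}$.

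Majorants of this form are stable under products, because $(1-C\nu)^{-2}\ll(1-2C\nu)^{-1}$. The bounds follow, since $\mathcal L$ is affine in $\mu$ and
$$W=\Big(\int_0^1\nabla_y^2\mathcal L(\varsigma tMv;\mu)\,d\varsigma\Big)Mv.$$
The coefficient of $t^n$ in $tMv$ has degree at most $n$, and this property is preserved by products. This gives the degrees. The same argument applies to the truncations. ∎

For $n<N$, the number $A_n$ depends only on $\nu^{(N)}$. Therefore
$$\nu^{(N)}(r)\le\frac1{2C_0}\quad\Longrightarrow\quad\sum_{n<N}A_nr^n\le2C_0.\tag{5.4}$$

### 5.2. Near and far components

Let $\sigma=\frac13\min(k_1,k_2-k_1)$. The four intervals $\pm k_s+[-\sigma,\sigma]$ are disjoint and do not contain $0$. Define
$$\mathbb L=\{\ell\in\mathbb Z^2:|\omega\cdot\ell|\le\sigma\}.$$
The wavenumber $\omega\cdot j$ lies in one of these intervals exactly when $j=\ell\pm e_s$ with $\ell\in\mathbb L$, and this representation is unique. We call such indices *near* and all other indices *far*.

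A trigonometric polynomial is *slow* if its spectrum lies in $\mathbb L$, and *far* if its spectrum consists of far indices. The corresponding Fourier projectors are $\Pi_{\rm slow}$ and $\Pi_{\rm far}$.

For odd slow $\varphi_1,\varphi_2$, even slow $a_1,a_2$, and even far $w$, set
$$\mathcal P(\varphi,a,w)=\sum_s(u_s\varphi_s+\chi_sa_s)+w.$$
Here $\varphi_s$ modulates a phase and $a_s$ modulates an amplitude.

**Lemma 5.2.** *Let $f=O(t^N)$ be a series whose coefficients $f_n$ are even and have degree at most $n+1$. Then $f=\mathcal P(\varphi,a,w)$ for a unique series $(\varphi,a,w)=O(t^N)$ of the above type. Moreover, $\varphi_{s,n}$ has degree at most $3n+2$.*

*Proof.* For a single even trigonometric polynomial $f$, the equation $\mathcal P_0(\varphi,a,w)=f$ means that $w=\Pi_{\rm far}f$ and
$$\hat a_s(\ell)\pm i\hat\varphi_s(\ell)=\hat f(\ell\pm e_s),\qquad \ell\in\mathbb L.\tag{5.5}$$
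It has a unique solution. This solution has the required parities, and its degree exceeds that of $f$ by at most one.

For a series, we solve successively
$$\mathcal P_0(\varphi_n,a_n,w_n)=f_n-\sum_s\sum_{1\le n'\le n}u_{s,n'}\varphi_{s,n-n'}.$$
By induction, each product on the right has degree at most $n'+1+3(n-n')+2\le3n+1$. The claim follows. ∎

### 5.3. The effective operator

Consider tuples $Y=(p,a,w,\dot\mu)$, where $a,w$ are as above, $p_1,p_2$ are even slow trigonometric polynomials of mean zero, and $\dot\mu\in\mathbb C^2$. We use two norms on this space:
$$
\begin{aligned}
\|Y\|_{\mathscr X}&=\|p\|+\|a\|+\|(1+D^2)w\|+|\dot\mu|,\\
\|Y\|_{\mathscr Y}&=\|p\|+\|a\|+\|w\|+|\dot\mu|.
\end{aligned}
$$
Completeness will not be needed.

Given $Y$, put
$$\dot v=\mathcal P(\partial^{-1}p,a,w),\qquad f=L\dot v+G\dot\mu,$$
and define
$$
\mathcal DY=\Big(\big(-\partial^{-1}\Pi_{\rm slow}(u_sf)\big)_s,\ \ \big(\Pi_{\rm slow}(\chi_sf)\big)_s,\ \ \Pi_{\rm far}f,\ \ \big(\hat{\dot v}(e_s)\big)_s\Big).\tag{5.6}
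$$
Since $f$ is even and $u_s$ is odd, each coefficient of the right side is again a tuple of the stated type. Thus $\mathcal D=\sum_nt^n\mathcal D_n$, with linear maps $\mathcal D_n:\mathscr X\to\mathscr Y$.

**Proposition 5.3.** *The operator $\mathcal D_0$ is bijective, and $\|\mathcal D_0^{-1}\|_{\mathscr Y\to\mathscr X}\le C$.*

*Proof.* Let $\ell\in\mathbb L\setminus\{0\}$, $\lambda=\omega\cdot\ell$ and $d_\pm=d(k_s\pm\lambda)$. By (5.1), (5.5) and the evenness of $d$, at $t=0$ we have
$$\hat f(\ell\pm e_s)=d_\pm\big(\hat a_s(\ell)\pm\hat p_s(\ell)/\lambda\big).$$
The Fourier coefficients at $\ell$ of the first two components of (5.6) are
$$\frac{\hat f(\ell+e_s)-\hat f(\ell-e_s)}{\lambda}\qquad\text{and}\qquad\hat f(\ell+e_s)+\hat f(\ell-e_s).$$
So $\mathcal D_0$ acts on $(\hat p_s(\ell),\hat a_s(\ell))$ by the block
$$
\begin{pmatrix}(d_++d_-)/\lambda^2&(d_+-d_-)/\lambda\\ (d_+-d_-)/\lambda&d_++d_-\end{pmatrix}.
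$$
Since $d$ is smooth near $k_s$ and vanishes there, this matrix extends continuously to $|\lambda|\le\sigma$. Its determinant is $4d_+d_-/\lambda^2$, with value $-4d'(k_s)^2$ at $\lambda=0$. By Lemma 2.1(b), the determinant never vanishes. The inverses of the blocks are therefore uniformly bounded.

At $\ell=0$, the operator acts by
$$\big((\hat a_s(0))_s,\dot\mu\big)\longmapsto\big((2\zeta_s\,\mathbf n_s\cdot\dot\mu)_s,(\hat a_s(0))_s\big),$$
which is invertible by Lemma 2.1(c). On far components it acts by $d(D)$, and $\|(1+D^2)w\|\le C\|d(D)w\|$ by Lemma 2.1(b). These blocks account for all the components, so summing their bounds completes the proof. ∎

**Proposition 5.4.** *For every $n\ge1$,*
$$\|\mathcal D_n\|_{\mathscr X\to\mathscr Y}\le Cn^3\,\Psi(n+2)\,A_n.$$

The definition of $\mathcal D$ contains the unbounded operator $\partial^{-1}$ twice, so this bound depends on cancellations. We prove it in Section 7, after deducing the main theorem.

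## 6. Proof of Theorem 4.1 using Proposition 5.4

Fix $\delta\in(0,1)$ with $2C_0\delta\le1$ and $2\delta\|\mathcal D_0^{-1}\|\le1$. Write
$$K^{(N)}(r)=\sum_{1\le n<N}\|\mathcal D_n\|r^n.$$

**Lemma 6.1.** *There is $C_1\ge1$ such that, with $B_N=C_1N^3\Psi(6N)^2$, the following hold for all $N\ge1$ and $r>0$.*

*(a) If $\nu^{(N)}(r)\le\delta$, then $K^{(N)}(r)\le B_N$.*

*(b) If $\nu^{(N)}(r)\le\delta$ and $K^{(N)}(r)\le\delta$, then $\sum_{N\le n<2N}\nu_nr^n\le B_N$.*

*Proof.* Part (a) follows from Proposition 5.4 and (5.4). We prove (b) in two steps.

**Step 1.** *A linear equation for the next $N$ coefficients.* Let $(v^\flat,\mu^\flat)$ be the truncation of $(v,\mu)$ to orders below $N$. Set
$$\dot v=v-v^\flat,\qquad\dot\mu=\mu-\mu^\flat,\qquad f=-\mathcal F(v^\flat,\mu^\flat).$$
Both $\dot v$ and $\dot\mu$ are $O(t^N)$. Taylor expansion of $\mathcal F$ at $(v,\mu)$ gives
$$L\dot v+G\dot\mu\equiv f\pmod{t^{2N}}.$$
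In particular, $f=O(t^N)$.

Use Lemma 5.2 to write $\dot v=\mathcal P(\varphi,a,w)$, and put $Y=(\partial\varphi,a,w,\dot\mu)=O(t^N)$. As $\varphi$ is odd, $\partial^{-1}\partial\varphi=\varphi$. By (3.2), $\hat{\dot v}(e_s)=0$. Hence
$$
\mathcal DY\equiv T:=\Big(\big(-\partial^{-1}\Pi_{\rm slow}(u_sf)\big)_s,\ \big(\Pi_{\rm slow}(\chi_sf)\big)_s,\ \Pi_{\rm far}f,\ 0\Big)\pmod{t^{2N}}.\tag{6.1}
$$
Because $Y$ and $f$ are $O(t^N)$, only the coefficients of $\mathcal D$ and $u_s$ of orders below $N$ enter (6.1).

**Step 2.** *Estimates.* For any series $H$, write $|H|_*=\sum_{N\le n<2N}\|H_n\|r^n$. We use the norm of $\mathscr X$ for $Y$ and that of $\mathscr Y$ for $T$.

Lemma 5.1, applied to the truncation, gives $|W(v^\flat,\mu^\flat)|_*\le2C_0$. The coefficients involved have degree at most $2N$, so $|f|_*\le CN$. For $n<2N$, the coefficient $(u_sf)_n$ has degree at most $2N+1$. Using (5.4), we obtain
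$$|T|_*\le CN\Psi(6N).$$

By (6.1),
$$|Y|_*\le\|\mathcal D_0^{-1}\|\big(|T|_*+K^{(N)}(r)|Y|_*\big).$$
The sum $|Y|_*$ is finite, and the choice of $\delta$ lets us absorb the last term. Thus $|Y|_*\le CN\Psi(6N)$.

For $n<2N$, Lemma 5.2 shows that $\varphi_{s,n}$ has degree at most $6N$. Hence $|\varphi|_*\le\Psi(6N)|Y|_*$. Applying (5.4) once more,
$$|\dot v|_*+|\dot\mu|_*\le CN\Psi(6N)^2.$$
The factor $n+1$ in $\nu_n$ is at most $2N$, and (b) follows. ∎

*Proof of Theorem 4.1.* We construct decreasing radii $r_N$, for $N=1,2,4,\dots$, such that
$$\nu^{(N)}(r_N)\le\delta\Big(1-\frac1{2N}\Big),\qquad K^{(N)}(r_N)\le\delta\Big(1-\frac1{2N}\Big).\tag{6.2}$$
For $N=1$, take $r_1=\delta/2$. Given $r_N$, define
$$\vartheta=\Big(\frac{\delta}{4NB_{2N}}\Big)^{1/N}<1,\qquad r_{2N}=\vartheta^2r_N.$$
By Lemma 6.1(b),
$$\nu^{(2N)}(\vartheta r_N)\le\nu^{(N)}(r_N)+\vartheta^NB_N\le\delta\Big(1-\frac1{4N}\Big).$$
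We may therefore apply Lemma 6.1(a) at order $2N$ and radius $\vartheta r_N$. It gives
$$K^{(2N)}(r_{2N})\le K^{(N)}(r_N)+\vartheta^NB_{2N}\le\delta\Big(1-\frac1{4N}\Big).$$
This proves (6.2) at order $2N$.

The radii do not depend on $\zeta$. Their limit $r_*$ satisfies
$$
\log\frac{r_1}{r_*}=\sum_N\frac2N\log\frac{4NB_{2N}}{\delta}\le C+4\sum_N\frac{\log\Psi(16N)}N\le C+64\,\mathfrak B,
$$
where the sums run over powers of two. Thus $r_*\ge C^{-1}e^{-64\mathfrak B}$, and (6.2) gives $\nu(r_*)\le\delta$.

It follows that $\|\eta_{n+1}(\cdot\,;\zeta)\|$ and $|\mu_n(\zeta)|$ are at most $r_*^{-n}$ for $n\ge1$ and $|\zeta_1|=|\zeta_2|=1$. The maximum principle in each $\zeta_s$, followed by homogeneity, gives
$$\|\eta_{n+1}(\cdot\,;\varepsilon)\|\le r_*^{-n}|\varepsilon|^{n+1},\qquad|\mu_n(\varepsilon)|\le r_*^{-n}|\varepsilon|^n\qquad(\varepsilon\in\mathbb C^2).\tag{6.3}$$
Since $\eta_n$ has degree at most $n$, the series converge in the stated domain. They still converge after applying a Fourier multiplier of polynomial growth.

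For small $\varepsilon$, the function $F(\eta,\mu)$ is therefore well defined and analytic in $\varepsilon$. Its Taylor series vanishes by Lemma 3.1, so $F(\eta,\mu)=0$. ∎

## 7. Estimates near the resonant wavenumbers

It remains to prove Proposition 5.4. Throughout this section, $\lambda=\omega\cdot\ell$ and $\lambda'=\omega\cdot\ell'$ whenever $\ell,\ell'$ are specified.

### 7.1. One factor of the small divisor

For every real $\lambda$, define
$$R_s(\lambda)=m(-D-\lambda)^\top\,q\;m(D+\lambda)\,u_s.$$
Then
$$L(u_sE_\ell)=E_\ell\,R_s(\omega\cdot\ell).\tag{7.1}$$

**Lemma 7.1.** *The coefficients $R_{s,n}(\lambda)$ and $(u_{s'}R_s(\lambda))_n$ have degrees at most $n+1$ and $n+2$, respectively. For $|\lambda|\le\sigma$,*
$$\|R_{s,n}(\lambda)\|+\|(u_{s'}R_s(\lambda))_n\|\le C(n+1)A_n|\lambda|.$$

*Proof.* The degrees follow from Lemma 5.1. The coefficient $R_{s,n}(\lambda)$ is the sum of the terms
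$$m(-\omega\cdot j'-\lambda)^\top\,\hat q_{n-n'}(j'-j)\,m(\omega\cdot j+\lambda)\,\hat u_{s,n'}(j)\,E_{j'},$$
with $0\le n'\le n$ and $|j|,|j'|\le n+1$. Since $m$ is Lipschitz, each term is Lipschitz in $\lambda\in[-\sigma,\sigma]$, with constant at most
$$C(n+1)\,|\hat q_{n-n'}(j'-j)|\,|\hat u_{s,n'}(j)|.$$
By (5.3), $R_s(0)=0$. Summing, and using Lemma 5.1 for $[q][u_s]$ and $[u_{s'}][q][u_s]$, gives both bounds. ∎

### 7.2. Two factors of the small divisor

The coupling between two phase modulations is
$$S(\ell',\ell)=\big\langle u_{s'}E_{-\ell'}\,L(u_sE_\ell)\big\rangle,$$
where we suppress $s,s'$ from the notation.

**Lemma 7.2.** *Let $\ell,\ell'\in\mathbb L\setminus\{0\}$. Then $S_n(\ell',\ell)=0$ unless $|\ell-\ell'|\le n+2$, and*
$$|S_n(\ell',\ell)|\le C(n+1)\,\Psi(n+2)\,A_n\,|\lambda|\,|\lambda'|.$$

*Proof.* By (7.1) and the symmetry (5.2),
$$S(\ell',\ell)=\big\langle E_{\ell-\ell'}\,u_{s'}R_s(\lambda)\big\rangle=\big\langle E_{\ell-\ell'}\,u_sR_{s'}(-\lambda')\big\rangle.$$
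Lemma 7.1 gives the vanishing statement, together with
$$|S_n(\ell',\ell)|\le C(n+1)A_n\min(|\lambda|,|\lambda'|).\tag{7.2}$$
Write $\Psi=\Psi(n+2)$.

**Step 1.** *Off-diagonal entries.* If $0<|\ell-\ell'|\le n+2$, then $|\lambda-\lambda'|\ge1/\Psi$. Hence $\max(|\lambda|,|\lambda'|)\ge1/(2\Psi)$, and
$$\min(|\lambda|,|\lambda'|)\le2\Psi|\lambda||\lambda'|.$$
The claim follows from (7.2).

**Step 2.** *Diagonal entries.* We have $S(\ell,\ell)=Q(\omega\cdot\ell)$, where
$$Q(\lambda)=\big\langle(m(D-\lambda)u_{s'})^\top\,q\;m(D+\lambda)u_s\big\rangle,\qquad\lambda\in\mathbb R.$$
Each coefficient $Q_n$ is continuous, and $Q_n(0)=0$ by (5.3).

The operator $L$ commutes with reflection, and $u_s,u_{s'}$ are both odd. Therefore $S(-\ell,-\ell)=S(\ell,\ell)$ for every $\ell\in\mathbb Z^2$. Since $\omega\cdot\mathbb Z^2$ is dense in $\mathbb R$, the function $Q_n$ is even.

The series $u_s$ and $u_{s'}$ have mean zero. Thus $Q_n$ involves $m$ only at points $\omega\cdot j\pm\lambda$ with $0<|j|\le n+1$. For $|\lambda|<1/\Psi$, none of these points is zero, so the corner of $\Lambda$ is never reached. On this interval $Q_n$ is smooth, and Lemma 5.1 gives $|Q_n''|\le C(n+1)A_n$. Since $Q_n(0)=Q_n'(0)=0$,
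$$|Q_n(\lambda)|\le C(n+1)A_n\lambda^2\qquad(|\lambda|<1/\Psi).$$
If instead $|\lambda|\ge1/\Psi$, then $|\lambda|\le\Psi\lambda^2$, and (7.2) gives the claim. ∎

### 7.3. Proof of Proposition 5.4

Formula (5.6) makes sense without the parity restrictions. Both norms are weighted $\ell^1$ norms of Fourier coefficients, so it suffices to bound $\mathcal D_n$ on single Fourier modes. Let $n\ge1$. We use repeatedly that there are at most $Cn^2$ indices $j$ with $|j|\le n+2$.

*Phase inputs.* Let $p_s=E_\ell$ with $\ell\in\mathbb L\setminus\{0\}$, and let all other inputs vanish. Then
$$\dot v=\frac{u_sE_\ell}{i\lambda},\qquad f=\frac{E_\ell R_s(\lambda)}{i\lambda}.$$
By Lemma 7.1, the second and third components of $\mathcal D_nY$ have norm at most $CnA_n$.

The Fourier coefficient of the first component at $\ell'\in\mathbb L\setminus\{0\}$ has modulus $|S_n(\ell',\ell)|/|\lambda\lambda'|$. By Lemma 7.2, this component has norm at most $Cn^3\Psi(n+2)A_n$.

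The entries of the last component are $\hat u_{s,n}(e_{s'}-\ell)/(i\lambda)$. They vanish unless $|\ell|\le n+2$, so they are at most $\Psi(n+2)A_n$ in modulus.

*Amplitude and far inputs.* Now $\dot v=\sum_s\chi_sa_s+w$ is independent of $t$, and $\|(1+D^2)\dot v\|\le C\|Y\|_{\mathscr X}$. The last component of $\mathcal D_nY$ is zero. For the others, it is enough to take $\dot v=E_j$ and allow a factor $1+|\omega\cdot j|^2$.

Since $q_n$ has degree at most $n$,
$$\|L_nE_j\|\le Cn\,(1+|\omega\cdot j|^2)A_n.$$
This bounds the second and third components. By (5.2) and (7.1), the Fourier coefficient of the first component at $\ell'\in\mathbb L\setminus\{0\}$ has modulus
$$\frac{\big|\langle E_{j-\ell'}R_{s,n}(-\lambda')\rangle\big|}{|\lambda'|}.$$
By Lemma 7.1, this is at most $CnA_n$, and it vanishes unless $|j-\ell'|\le n+1$. The sum over $\ell'$ is at most $Cn^3A_n$.

*Parameter inputs.* Here $\dot v=0$ and $f=G\dot\mu$. By Lemma 5.1, both $G_n$ and $(u_sG)_n$ have degree at most $n+2$ and norm at most $CnA_n$. Applying $\partial^{-1}$ costs at most a factor $\Psi(n+2)$.

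These three cases prove Proposition 5.4, and complete the proof of Theorem 4.1. ∎

## Appendix A. From the lifted equation to water waves

The argument for Bernoulli's law below is the usual one for Babenko's equation; compare [BDT]. We include it because the surface is not periodic.

*Proof of Theorem 4.2.* Fix $\theta^0$. Functions on $\mathbb T^2$ will be evaluated at $\theta^0+\omega\alpha$, $\alpha\in\mathbb R$, so that $\partial=d/d\alpha$.

**Step 1.** *The conformal map.* For a smooth real function $f$ on $\mathbb T^2$ and $\gamma=\alpha+i\beta$ with $-h<\beta<0$, define
$$\mathcal Hf(\gamma)=\sum_j\big(\Lambda(\omega\cdot j)-\omega\cdot j\big)\hat f(j)\,e^{ij\cdot\theta^0+i(\omega\cdot j)\gamma}.$$
This function is holomorphic, continuous up to the boundary, and bounded by $C\|Mf\|$. On $\beta=0$ it equals $\Lambda f+i\partial f$.

If $h<\infty$, it is real on $\beta=-h$, because $(\Lambda(\xi)-\xi)e^{h\xi}=\xi/\sinh(h\xi)$ is real and even. If $h=\infty$, only negative wavenumbers contribute, and $\mathcal Hf\to0$ uniformly as $\beta\to-\infty$.

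Let $z$ be a primitive of $1+\mathcal H\eta$, normalized so that
$$z(\alpha)=x(\alpha)+i\eta,\qquad x(\alpha)=\rho\alpha+X,$$
where
$$\rho=1+\Lambda(0)\hat\eta(0),\qquad X=\partial^{-1}\Lambda\eta.$$
Condition (4.1) implies $\log\Psi(n)=o(n)$. By (6.3), the function $X$ is therefore analytic in $(\theta,\varepsilon)$, and is $O(|\varepsilon|)$ in $C^1(\mathbb T^2)$. Also, $\rho=1+O(|\varepsilon|^2)$, with $\rho=1$ if $h=\infty$.

For small $\varepsilon$, we have $|z'-1|\le\frac12$ on a convex domain, so $z$ is bi-Lipschitz. It maps $\beta=0$ onto a graph $y=\Xi(x)$. If $h<\infty$, it maps $\beta=-h$ onto a horizontal line. Averaging over $\alpha$ shows that this line has height $\hat\eta(0)-h\rho=-h$. In either case, $z$ is a conformal map onto the fluid domain.

**Step 2.** *Bernoulli's law.* On $\beta=0$, put $J=|z'|$ and
$$B=\frac b2-g\eta+\tau\kappa,\qquad U=\partial_{y_2}\mathcal L(M\eta;\mu)=\frac b2\eta-\frac g2\eta^2-\tau\Big(\frac{x_\alpha}J-1\Big).$$
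The identities
$$x_\alpha=1+\Lambda\eta,\qquad\partial(\eta_\alpha/J)=x_\alpha\kappa,\qquad\partial(x_\alpha/J)=-\eta_\alpha\kappa$$
give
$$\partial U=\eta_\alpha B,\qquad F(\eta,\mu)=x_\alpha B-\frac b2+\Lambda U.$$
Since $F=0$, we obtain $B\overline{z'}=b/2-\mathcal HU$. Hence
$$BJ^2=z'\,(b/2-\mathcal HU)\qquad\text{on }\beta=0.$$

The right side is bounded and holomorphic, and it is real on every boundary line. By Schwarz reflection and Liouville's theorem, it is constant. The constant is close to $b_0/2>0$, and we call it $c^2/2$. If $h=\infty$, letting $\beta\to-\infty$ gives $c^2=b$.

Now set $\psi=-c\operatorname{Im}z^{-1}$, where $z^{-1}$ is the inverse map. This function is harmonic and constant on each boundary component. On the surface, $|\nabla\psi|^2=c^2/J^2=2B$, and so
$$\tfrac12|\nabla\psi|^2+g\eta-\tau\kappa=\tfrac b2.$$
In deep water $z'\to1$, which gives $\nabla\psi\to(0,-c)$. Thus $(\Xi,\psi)$ is a steady wave.

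**Step 3.** *The surface in physical coordinates.* For small $\varepsilon$, the map
$$\Theta(\theta)=\theta+\rho^{-1}X(\theta)\,\omega$$
is an analytic diffeomorphism of $\mathbb T^2$. It sends $\theta^0+\omega\alpha$ to $\theta^0+\omega x(\alpha)/\rho$. Therefore (a) holds with $Z=\eta\circ\Theta^{-1}$. Since $X$ is odd and $\eta$ is even, $Z$ is even.

When $\varepsilon_s=0$, Lemma 3.1 shows that $\eta$ and $X$ do not depend on $\theta_s$. The same is then true of $Z$. By analyticity in $\varepsilon$,
$$\hat Z(e_s)=\varepsilon_s\big(1+O(|\varepsilon|)\big).$$
If $\varepsilon_1\varepsilon_2\ne0$, both coefficients are nonzero, so no nontrivial translation of $\mathbb T^2$ preserves $Z$.

A period $x_0\ne0$ of $\Xi$ would, by density of $\mathbb R\omega$, make $Z$ invariant under translation by $\omega x_0/\rho$. This forces $k_1/k_2\in\mathbb Q$, a contradiction. Likewise, suppose that $\Xi$ is symmetric about $x_1$, and let $\theta^1=\theta^0+\omega x_1/\rho$. By evenness and density, $Z$ is invariant under translation by $2\theta^1$. Hence $\theta^1\in\{0,\pi\}^2$, which proves (b). ∎

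*Proof of Corollary 4.3.* The roots satisfy
$$\frac{c_0^4}{g\tau}=\frac{(k_1+k_2)^2}{k_1k_2}.$$
Thus $c_0\mapsto k_1/k_2$ is a diffeomorphism from $((4g\tau)^{1/4},\infty)$ onto $(0,1)$, and (4.1) holds for almost every $c_0$. By Lemma 2.1, $\mu_0=(c_0^2,\tau)$.

Multiplying all lengths of a deep-water wave by $\varsigma$ produces a wave with the same gravity, squared speed $\varsigma c^2$, and surface tension multiplied by $\varsigma^2$. Apply this to the wave of Theorem 4.2 with $\varsigma=(\tau/\tau(\varepsilon))^{1/2}=1+O(|\varepsilon|^2)$. ∎
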